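\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dens}{\operatorname{dens}}

\title{Unit Distances with Rational Coordinates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Erd\H os conjectured that $n$ points in the plane determine at most $n^{1+C/\log\log n}$ unit distances. This was recently disproved using number fields of growing degree. For points with rational coordinates the conjecture is open, and the best known upper bound has been the general one, $O(n^{4/3-\delta})$ with a tiny $\delta>0$. We show that $n$ rational points determine $O(n^{6/5+\varepsilon})$ unit distances, however large their numerators and denominators are. For coordinates in a number field of degree $d$ the bound is $C_\varepsilon^d\,n^{6/5+\varepsilon}$. The proof uses the bicycle monodromy of closed polygons to limit the number of paths of length five between two vertices, together with a structure theorem for extremal unit distance graphs at a large prime. We also prove Erd\H os's conjectured bound for rational points whose denominators are bounded by a power of $n$.
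\end{abstract}

\section{Introduction}

In 1946 Erd\H os \cite{Erd} raised the problem of determining $u(n)$, the largest number of pairs at distance one in a set of $n$ points in the plane. A scaled grid gave him $u(n)>n^{1+c/\log\log n}$, and he expected a matching upper bound. Spencer, Szemer\'edi and Trotter \cite{SST} proved that $u(n)=O(n^{4/3})$. Both exponents moved in 2026. A construction of OpenAI \cite{OAI1}, explained in \cite{ABG}, disproved the conjecture, and Sawin \cite{Saw} showed that $u(n)>n^{1.014}$ for infinitely many $n$. These point sets have coordinates in number fields whose degree grows like $\log n$. In the other direction, OpenAI \cite{OAI2} proved that $u(n)=O(n^{4/3-\delta})$ for some $\delta>0$, and Solymosi \cite{Sol} obtained the explicit value $\delta=1/(3.375\cdot10^{149})$.

Much more is known if the directions are restricted. Schwartz, Solymosi and de Zeeuw \cite{SSZ} used Mann's theorem to show that at most $n^{1+6/\sqrt{\log n}}$ unit distances have a root of unity as their direction. Schwartz \cite{Sch} proved the bound $n^{1+\varepsilon}$ for directions in a multiplicative group of rank at most $c_\varepsilon\log n$. These results do not cover points with rational coordinates, because the rational points of the unit circle form a group of infinite rank. As far as we know, nothing better than the general bound was available in that case.

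We will show that $n$ rational points determine $O(n^{6/5+\varepsilon})$ unit distances. The same holds in every number field, with a constant that is at most exponential in the degree. So the exponent $6/5+o(1)$ is valid whenever the degree is $o(\log n)$, which is just short of the degrees used in the counterexamples. We do not improve the bound for arbitrary real points, and we do not expect $6/5$ to be optimal. For rational points with denominators bounded by a power of $n$, a separate short argument gives the tight bound $n^{1+O(1/\log\log n)}$.

Section~\ref{sec:main} has the statements and a sketch of the proof. The algebraic tool is developed in Section~\ref{sec:bicycle}, and the structure of extremal graphs at a large prime in Section~\ref{sec:prime}. The main results are proved in Section~\ref{sec:heights} and compared with the known constructions in Section~\ref{sec:lower}.

\section{Main Results and Proof Sketch}\label{sec:main}

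Write $u(P)$ for the number of unit distances in a finite set $P\subset\mathbb R^2$.

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$ there is a constant $C$ with the following property. If $P$ is a set of $n$ points in $\mathbb R^2$ whose coordinates lie in a number field of degree $d$, then $u(P)\le C^d\,n^{6/5+\varepsilon}$.
\end{theorem}

Dividing a set by one of its distances at most doubles the degree, so we get the following.

\begin{corollary}
Among $n$ points of $\mathbb Q^2$, no distance occurs more than $O_\varepsilon(n^{6/5+\varepsilon})$ times.
\end{corollary}

The outline of the proof is that of \cite{SSZ}: many edges produce many paths between two vertices, and an algebraic theorem forbids this. In place of Mann's theorem we use the trace of a product of $2\times2$ matrices attached to a closed walk. A graph with more than $n^{6/5+\varepsilon}$ edges has many paths of length five with the same ends, and we show that its angles are then algebraic over these traces. In particular, the angles cannot have much larger height than the traces.

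On the other hand, a prime contributes to the height of an angle as soon as it divides the denominator of one vertex, while it contributes to the height of a trace only if it divides the denominators of two \emph{adjacent} vertices. In an extremal graph, small sets of vertices span few edges. So we get a contradiction if each prime divides only a small proportion of the denominators. We prove that this is true for all large primes, after a change of coordinates. The small primes are dealt with by discarding edges, which costs the factor $C^d$.

Several ideas come from \cite{OAI2}, and also appear in \cite{Sol}: passing to a maximizing subgraph, studying the two complex coordinates at all places, and the observation that rare exceptional vertices are seldom adjacent. The field of numbers of negligible height is also taken from \cite{OAI2}. The new ingredients are the use of the monodromy (Theorem~\ref{thm:bicycle} and Lemma~\ref{lem:trace}) and Theorem~\ref{thm:prime}.

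For small denominators we can prove the bound that Erd\H os conjectured. The denominator is allowed to vary from point to point.

\begin{theorem}\label{thm:den}
Let $Q\ge3$, and let $P$ be a set of $n$ points, each of the form $(a/c,b/c)$ with integers $a,b$ and $1\le c\le Q$. Then $u(P)\le n\,Q^{C/\log\log Q}$, where $C$ is an absolute constant.
\end{theorem}

We identify the plane with $\mathbb C$ and give a point $p$ the coordinates $x_p=p$ and $y_p=\bar p$. If $p$ and $q$ are at distance one, then the \emph{step} $\zeta_{pq}=x_p-x_q$ satisfies
\begin{equation}\label{eq:edge}
y_p-y_q=1/\zeta_{pq}.
\end{equation}
A \emph{normalization} is a change of coordinates $x\mapsto(x-x_0)/z$, $y\mapsto z(y-y_0)$. It preserves \eqref{eq:edge}. A \emph{unit distance graph} is any graph all of whose edges have length one. The two sides of a bipartite graph are regarded as disjoint, even if they share points. We fix $\tau$ with $1/5<\tau<1$ and will prove that $u(P)\le C^dn^{1+\tau}$.

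\section{The Bicycle Monodromy}\label{sec:bicycle}

Let $\lambda$ be an indeterminate. For a walk $W$ with steps $\zeta_1,\dots,\zeta_j$ put
\[
M(\zeta)=\begin{pmatrix}1&\lambda\zeta\\ \lambda/\zeta&1\end{pmatrix},\qquad M_W=M(\zeta_1)\cdots M(\zeta_j).
\]
For a closed polygon, $M_W$ is a form of the monodromy of the discrete bicycle transformation studied by Tabachnikov and Tsukerman \cite{TT}. We have $\det M(\zeta)=1-\lambda^2$ and $M(\zeta)M(-\zeta)=(1-\lambda^2)I$. The next theorem is about an infinite graph, which will later be a limit of finite ones.

\begin{theorem}\label{thm:bicycle}
Let $L$ be an algebraically closed field of characteristic zero with an involution $z\mapsto\bar z$, and let $k$ be an algebraically closed subfield preserved by the involution. Let $G$ be a bipartite graph whose sides are subsets of $L$, such that every step $\zeta_{pq}=p-q$ satisfies $\zeta\bar\zeta=1$. Suppose that
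\begin{enumerate}
\item[(i)] for every vertex $p$ and every nonzero $f\in L[X_1,\dots,X_5]$, there are infinitely many walks of length five from $p$ to one and the same vertex whose steps satisfy $f(\zeta_1,\dots,\zeta_5)\neq0$;
\item[(ii)] $\tr M_W\in k[\lambda]$ for every closed walk $W$.
\end{enumerate}
Then $\zeta_{pq}/\zeta_{pq'}\in k$ for any two edges $pq$ and $pq'$.
\end{theorem}

\begin{proof}
Fix $p$. The matrices $(1-\lambda^2)^{-|W|/2}M_W$, for closed walks $W$ at $p$, form a group $\Gamma\subset SL_2(L(\lambda))$ with traces in $k(\lambda)$. For $a\in L\cup\{\infty\}$, let $O_a$ be the ring of rational functions that are regular at $a$, and let $\mathcal T_a$ be the tree of $O_a$-lattices in $L(\lambda)^2$ up to scaling \cite[Chapter II]{Ser}. Let $o$ be the vertex $O_a^2$. Its neighbours are indexed by $L\cup\{\infty\}$.

\medskip\noindent\emph{Step 1: the action on $\mathcal T_a$ for $a=\pm1$.}
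Here $M(\zeta)$ sends $o$ to the neighbour $a\zeta$. So the vertices $M(\zeta_1)\cdots M(\zeta_i)o$ form a walk in $\mathcal T_a$, which backtracks exactly when $\zeta_{i+1}=-\zeta_i$. This embeds the universal cover of the component of $p$ in $\mathcal T_a$, and identifies $\Gamma$ with the free group $\pi_1(G,p)$.

Every edge $pq$ is the first edge of a reduced closed walk at $p$, because by (i) there are two different reduced walks from $q$ with the same end, neither starting with $qp$. The corresponding element of $\Gamma$ translates $\mathcal T_a$ along an axis, and the ray from $o$ to its attracting end passes through the neighbour $a\zeta_{pq}$. Since $p$ has infinite degree, $\Gamma$ is not cyclic. Hence it is not solvable, it is absolutely irreducible, and it contains $g_1,g_2$ with $t=\tr[g_1,g_2]-2\neq0$.

\medskip\noindent\emph{Step 2: the action on $\mathcal T_a$ for $a\ne\pm1$.}
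Now $\Gamma\subset SL_2(O_a)$. If $\Gamma$ fixes a vertex at distance $m$ from $o$, then it is triangularizable to order $m$ at $a$, so $t$ vanishes to order at least $m$ there. Thus the subtree fixed by $\Gamma$ is bounded. Since $t\in k(\lambda)$, this subtree is $\{o\}$ unless $a\in k\cup\{\infty\}$.

We claim that for $a\notin\{0,\pm1,\infty\}$ the fixed subtree is a path. Suppose that $\Gamma$ fixes a vertex $o'$ at distance $m$ from $o$ and three of its neighbours. Put $R=O_a/(\lambda-a)^{m+1}$ and consider the connected algebraic group $\mathcal G=L^2\times SL_2(R)$ over $L$. Let $\mathcal H\subset\{0\}\times SL_2(R)$ be the stabilizer of the four vertices. If $m=0$, their orbit has dimension $3$. If $m\ge1$, the orbit of $o'$ has dimension $m$, and the stabilizer of $o'$ acts as the full affine group on the neighbours of $o'$ further from $o$. In both cases $\dim\mathcal H\backslash\mathcal G\ge5$.

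Choose a square root of $1-\lambda^2$ in $R$ and put
\[
g(\zeta)=\bigl(\zeta,\ 1/\zeta,\ M(\zeta)/\sqrt{1-\lambda^2}\bigr)\in\mathcal G .
\]
Let $\mathsf e,\mathsf f,\mathsf h$ be the standard basis of $\mathfrak{sl}_2$ and let $c=\lambda/(1-\lambda^2)$. Then
\[
\zeta g'(\zeta)g(\zeta)^{-1}=\zeta\,(1,0,c\,\mathsf e)-\zeta^{-1}(0,1,c\,\mathsf f)-(0,0,\lambda c\,\mathsf h).
\]
Neither $\lambda c$ nor its derivative vanishes at $a$, so its positive powers span $R$. It follows that the three vectors on the right generate a Lie algebra containing $R\mathsf e$ and $R\mathsf f$, hence $\mathfrak{sl}_2(R)$, hence also $L^2$. So the elements $g(\zeta)g(\zeta')^{-1}$ lie in no proper closed subgroup of $\mathcal G$.

Let $Z_j\subset\mathcal H\backslash\mathcal G$ be the closure of the set of all $\mathcal Hg(\zeta_1)\cdots g(\zeta_j)$ with $\zeta_i\in L^*$. It is irreducible. If $\dim Z_{j+1}=\dim Z_j$, then $Z_jg(\zeta)=Z_{j+1}$ for every $\zeta$, so $Z_j$ is invariant under $\mathcal G$ and has dimension at least $5$. Therefore $\dim Z_5=5$, and the map $(L^*)^5\to Z_5$ has finite fibres outside the zero set of some nonzero polynomial. But walks of length five from $p$ with the same end have the same image. This contradicts (i) and proves the claim.

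\medskip\noindent\emph{Step 3: automorphisms.}
Let $\sigma\in\operatorname{Aut}(L/k)$ act on $L(\lambda)$ through the coefficients. The representations $g\mapsto g$ and $g\mapsto\sigma(g)$ of $\Gamma$ are absolutely irreducible and have the same character. So there is $T\in GL_2(L(\lambda))$, unique up to a scalar, such that the semilinear map $\tilde\sigma=T\circ\sigma$ of $L(\lambda)^2$ commutes with $\Gamma$. For $a\in k\cup\{\infty\}$ this defines an action of $\operatorname{Aut}(L/k)$ on $\mathcal T_a$ that commutes with $\Gamma$. We show that $\tilde\sigma$ fixes $o$ whenever $\sigma$ is a square.

If $a=\pm1$, then $\tilde\sigma$ fixes the attracting ends found in Step 1, so it fixes $o$ and all the neighbours $a\zeta_{pq}$. If $a\in k\setminus\{0,\pm1\}$, then the action preserves the finite path of Step 2, and squares fix this path pointwise. If $a\in\{0,\infty\}$, then the orbit of $o$ is bounded, so it has a centre in the tree. The two maps
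\[
\iota(v_1,v_2)=(v_1(-\lambda),-v_2(-\lambda)),\qquad \iota'(v_1,v_2)=(\bar v_2,\bar v_1)
\]
commute with $M(\zeta)$ when $\zeta\bar\zeta=1$. Hence they normalize the action. They also fix $o$, so they fix the centre of its orbit. On the neighbours of $o$ they act by $z\mapsto-z$ and $z\mapsto1/\bar z$, which have no common fixed point. So the centre is $o$, and $\tilde\sigma$ fixes it.

Thus, for a square $\sigma$, the matrix $T$ fixes $o$ in $\mathcal T_a$ for all $a\in k\cup\{\infty\}$. For the remaining $a$, the vertex $To$ is fixed by $T\sigma(\Gamma)T^{-1}=\Gamma$, so again $To=o$. Hence $T$ defines a morphism from the projective line to the affine variety $PGL_2$, and we may take $T$ to be constant. By uniqueness, $\iota\tilde\sigma\iota^{-1}$ is a scalar multiple of $\tilde\sigma$, so $T$ is diagonal or antidiagonal. As $\tilde\sigma$ fixes the neighbours $\zeta_{pq}$ and $\zeta_{pq'}$ in $\mathcal T_1$, the ratio $\xi=\zeta_{pq}/\zeta_{pq'}$ satisfies $\sigma(\xi)=\xi^{\pm1}$.

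If $\xi\notin k$, then $\xi$ is transcendental over $k$, and some automorphism of $L/k$ sends it to $\xi+1$. The square of this automorphism sends it to $\xi+2\ne\xi^{\pm1}$, a contradiction.
\end{proof}

\section{Extremal Graphs at a Large Prime}\label{sec:prime}

For $0<\eta\le1$ put
\[
\Phi_\eta(a,b)=(ab)^\tau(a^\eta+b^\eta)^{(1-\tau)/\eta}.
\]
We call a bipartite graph $(A,B,E)$ \emph{$\eta$-extremal} if no subgraph has a larger value of $|E|/\Phi_\eta(|A|,|B|)$. Let $\PP$ be the uniform probability measure on $E$, and let $\mu$ denote density in $A$ or in $B$. If $A'\subset A$ and $B'\subset B$ have densities $s$ and $t$, then extremality gives
\begin{equation}\label{eq:expand}
\PP(A'\times B')\le(st)^\tau\bigl(\vartheta s^\eta+(1-\vartheta)t^\eta\bigr)^{(1-\tau)/\eta}\le\max(s,t)^{1+\tau},
\end{equation}
where $\vartheta=|A|^\eta/(|A|^\eta+|B|^\eta)$.

\begin{theorem}\label{thm:prime}
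For $N=1,2,\dots$, let $(A_N,B_N,E_N)$ be an $\eta_N$-extremal unit distance graph with coordinates $x_p,y_p$ in a number field, and let $v_N$ be a finite place of that field. Suppose that $\eta_N\to0$, that $|E_N|/\max(|A_N|,|B_N|)\to\infty$, and that the residue characteristic of $v_N$ tends to infinity. Then, after a normalization, all but a proportion $o(1)$ of the vertices on each side satisfy $|x_p|_{v_N}\le1$ and $|y_p|_{v_N}\le1$.
\end{theorem}

The proof takes up the rest of this section. We look at the $v_N$-adic digits of $x_p$ for a random edge $pq$. The main task is to rule out that infinitely many of them are random while every initial segment has positive probability. In that situation, the Szemer\'edi--Trotter theorem in the residue field shows that each random digit carries a bounded amount of information on average (Lemmas~\ref{lem:step} and~\ref{lem:light}). We then show that this is impossible in characteristic zero (Lemma~\ref{lem:terminal}).

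It is enough to prove the theorem along every nonprincipal ultrafilter, so we pass to an ultraproduct. We obtain a hyperfinite graph $(A,B,E)$ and a valued field $F$, with valuation ring $O$, uniformizer $\varpi$, and residue field of characteristic zero. Sets, functions and measures that we choose are internal, and constants are standard. A set is \emph{negligible} if its mass is infinitesimal, and \emph{appreciable} otherwise. ``Almost every'' refers to the Loeb measure; see \cite{ES} for its basic properties, including Fubini's theorem.

Edges are written $pq$ with $p\in A$ and $q\in B$, and every statement has a mirror version with the sides exchanged. We write $\PP_p$ and $\PP_q$ for the uniform measures on the edges at $p$ and at $q$. Almost every edge has ends of infinite degree. By \eqref{eq:expand}, each single vertex has negligible mass, and there are constants $\alpha,\beta\in[\tau,1]$ with $\alpha+\beta=1+\tau$ such that
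\begin{equation}\label{eq:holder}
\PP(A'\times B')\le(1+o(1))\,\mu(A')^\alpha\mu(B')^\beta
\end{equation}
whenever the left side is appreciable.

\begin{lemma}\label{lem:labels}
Suppose that some of the edges are labelled, and that each vertex meets at most $M$ labels. Then the label classes of mass at most $\delta\le1$ have total mass at most $2M\delta^{\tau/2}$.
\end{lemma}

\begin{proof}
Let a class have mass $\theta\le\delta$, and let its sets of ends have densities $s$ and $t$. By \eqref{eq:expand}, $\theta^{1/(1+\tau)}\le s+t$, so $\theta\le\delta^{\tau/2}(s+t)$. Sum over the classes.
\end{proof}

Let $D(x,r)$ and $\bar D(x,r)$ be the open and closed discs in $F$ of radius $r\in|F^*|$. Any two discs are nested or disjoint. Given a hyperfinite probability measure $\nu$ on $F$, we call $D(x,r)$ \emph{$\nu$-light} if it has at most half the mass of $\bar D(x,r)$. We will use three simple facts.
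\begin{enumerate}
\item[(F1)] If $\nu'$ is another such measure, the union of the discs with $\nu(D)\le\delta\nu'(D)$ has $\nu$-mass at most $\delta$, since the maximal ones are disjoint. So for $\nu$-almost every $x$, every $\nu'$-appreciable disc containing $x$ is $\nu$-appreciable.
\item[(F2)] Given $a\in F$, for $\nu$-almost every $x$ both $\bar D(a,|x-a|)$ and the complement of $D(a,|x-a|)$ are $\nu$-appreciable, since each of these families of sets is nested.
\item[(F3)] Every disc $D$ has a \emph{$\nu$-centre}, by which we mean a point $a\in D$ such that $D(x,|x-a|)$ is $\nu$-light for all $x\in D\setminus\{a\}$. To find one, repeatedly pass to a heaviest maximal subdisc.
\end{enumerate}
The mass of a disc around $x_p$ always refers to the distribution of $x_p$, under $\PP$ unless another measure is named. The same convention applies to other functions of a vertex.

\begin{lemma}\label{lem:transfer}
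Let $\psi:A\to F$. For almost every edge $pq$, a disc around $\psi(p)$ is appreciable if and only if it is $\PP_q$-appreciable.
\end{lemma}

\begin{proof}
One direction is (F1). For the other, fix constants $\gamma,\delta\in(0,1)$. Label $pq$ by the largest disc around $\psi(p)$ of mass at most $\delta$, provided that this disc has $\PP_q$-mass at least $\gamma$. Each vertex meets at most $1/\gamma$ labels, so the labelled edges have mass at most $2\delta^{\tau/2}/\gamma$. Let $\delta\to0$ and then $\gamma\to0$.
\end{proof}

Call a vertex $p$ \emph{terminal} if there is a radius $r$ such that $\bar D(x_p,r)$ is appreciable and $D(x_p,r)$ is negligible. Such a radius is unique. Otherwise call $p$ \emph{branching}. By saturation, both conditions are Loeb measurable. Fix a countable set $\Sigma\subset F$ that meets every appreciable disc, for both sides. It exists because the minimal discs of mass at least $1/j$ are disjoint.

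\begin{lemma}\label{lem:sharp}
After deleting a null set of edges, all edges at a terminal vertex have the same value of $|\zeta|$, and all neighbours of a terminal vertex are terminal.
\end{lemma}

\begin{proof}
We discard null sets and use Lemma~\ref{lem:transfer} without further comment. Let $pq$ be an edge with $p$ terminal of radius $r$, and put $x=x_p$ and $\rho=|\zeta_{pq}|$. By (F2), $\bar D(x,\rho)=\bar D(x_q,\rho)$ is $\PP_q$-appreciable, so $r\le\rho$.

By \eqref{eq:edge}, the neighbours of $q$ with first coordinate in $D(x,r)$ are exactly those with second coordinate in $D(y_p,r/\rho^2)$. So the latter disc is negligible. If $r<\rho$, the same holds for the closed discs, so $\bar D(y_p,r/\rho^2)$ is appreciable. Two edges at $p$ with $\rho_1<\rho_2$ would therefore give an appreciable disc inside a negligible one. This proves the first statement.

Next fix $s\in\Sigma$, put $\psi(p)=y_p-1/(x_p-s)$, and suppose that $t=|x_q-s|$ satisfies $0<t<\rho$. Let $x^*=x_q+s-x$, so that $|x-x^*|=\rho$. If $p'$ is a neighbour of $q$ with first coordinate $x'$, then
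\[
|\psi(p')-\psi(p)|=\frac{t}{\rho^2}\cdot\frac{|x'-x|\,|x'-x^*|}{|x'-x_q|\,|x'-s|}.
\]
This is at least $tr/\rho^3$ unless $x'\in D(x,r)\cup D(x^*,r)$. Both of these discs are $\PP_q$-negligible; for the second, apply (F1) to the distribution of $x$ under $\PP_q$ and its image under $x\mapsto x^*$. On the other hand, the expression is at most $tr/\rho^3$ on a $\PP_q$-appreciable set, namely $\bar D(x,r)$ if $r<\rho$, and the complement of $D(x_q,\rho)$ if $r=\rho$. So $tr/\rho^3$ is the unique radius at which the closed disc around $\psi(p)$ is appreciable and the open one is not. Hence $t$ is determined by $p$ and $s$.

Suppose that $q$ is branching. By (F2), $\bar D(x_q,\rho)$ is $\PP_p$-appreciable, hence so is $D=D(x_q,\rho)$. Let $t_0$ be least such that $\bar D(x_q,t_0)$ has at least half of the $\PP_p$-mass of $D$. Then $D(x_q,t_0)$ is appreciable, so it contains some $s\in\Sigma$. By the previous paragraph, almost all edges $pq'$ with $x_{q'}\in D$ satisfy $|x_{q'}-s|=|x_q-s|<t_0$. This contradicts the choice of $t_0$.
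\end{proof}

We want to show that almost every edge has terminal ends. \emph{Until the end of Lemma~\ref{lem:terminal}, assume the contrary.} Then the edges with two branching ends have positive measure. For almost every such edge, the discs $D(x_p,|\zeta_{pq}|)$ and $D(x_q,|\zeta_{pq}|)$ are appreciable, as in the last proof. So this pair of discs is determined by two points of $\Sigma$, and there are only countably many such pairs. After a normalization, we get an appreciable set $E_0$ of edges with branching ends such that
\[
x_p\in D_0=D(1,1),\qquad x_q\in D_0'=D(0,1).
\]
For $x,a\in D_0$ and $s,b\in D_0'$, a direct computation gives
\begin{equation}\label{eq:comm}
\frac1{x-s}-\frac1{x-b}-\frac1{a-s}+\frac1{a-b}=-2(x-a)(s-b)\,\omega,\qquad|\omega-1|<1 .
\end{equation}

Since $\tau>1/5$, there is $\tau'<\tau$ with $\alpha+\beta<6\tau'$. The numbers $\alpha/\tau'-2$ and $\beta/\tau'-2$ have sum less than $2$, so their product is less than $1$ if both are positive. Hence there is a constant $\kappa>0$ with
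\begin{equation}\label{eq:kappa}
\alpha/\tau'<2+\kappa,\qquad \beta/\tau'<2+1/\kappa .
\end{equation}
For an appreciable set $E'$ of edges, with sets of ends $A'$ and $B'$, put
\[
\Psi(E')=(1+\tau-\tau')\log\PP(E')-\alpha\log\mu(A')-\beta\log\mu(B').
\]
By \eqref{eq:holder},
\begin{equation}\label{eq:psi}
\Psi(E')\le(\tau-\tau')\log\PP(E')+1 .
\end{equation}
Suppose that a subset of $E'$ of relative mass at least $\gamma$ is labelled, and that each vertex of $A$ meets at most $M_A$ labels and each vertex of $B$ at most $M_B$, where $\gamma>0$, $M_A$ and $M_B$ are standard. Then some appreciable class $E''$, of relative mass $\theta$ in $E'$, satisfies
\begin{equation}\label{eq:gain}
\Psi(E'')-\Psi(E')\ge\tau'\log(1/\theta)-\alpha\log M_A-\beta\log M_B-2\log(3/\gamma).
\end{equation}
Indeed, the classes whose ends in $A$ have density more than $3M_A\theta\mu(A')/\gamma$ have total relative mass at most $\gamma/3$, and likewise for $B$. All other classes satisfy \eqref{eq:gain}, and one of them is appreciable by Lemma~\ref{lem:labels}.

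The next lemma uses the complex Szemer\'edi--Trotter theorem of T\'oth \cite{Tot} and Zahl \cite{Zah}: $n_1$ points and $n_2$ lines in $\mathbb C^2$ have $O((n_1n_2)^{2/3}+n_1+n_2)$ incidences. It holds in any field of characteristic zero, since finitely generated subfields embed in $\mathbb C$.

\begin{lemma}\label{lem:step}
There is a constant $C$ with the following property. For every appreciable $E'\subset E_0$ and all $a\in D_0$ and $b\in D_0'$, there is an appreciable $E''\subset E'$ with $\Psi(E'')\ge\Psi(E')-C$ on which one of the discs
\[
X=D(x_p,|x_p-a|),\qquad X'=D(x_q,|x_q-b|)
\]
is constant.
\end{lemma}

\begin{proof}
In this proof, masses are relative to $E'$. We ignore the negligible set of edges with $x_p=a$ or $x_q=b$. For $pq\in E'$, let $e^{-l_A}$ be the proportion of the edges of $E'$ at $p$ that have the same $X'$, and let $e^{-l_B}$ be the proportion of those at $q$ that have the same $X$. By (F2) and branching, $X$ and $X'$ are appreciable almost everywhere. So they take countably many values outside a null set, and $l_A,l_B$ are finite almost everywhere.

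By the symmetry of \eqref{eq:kappa}, we may assume that $l_B\ge\kappa l_A$ for at least half of the edges. Then there is a standard integer $m\ge1$ such that
\[
E_1=\{m-1\le l_A<m,\quad l_B\ge\kappa(m-1)\}
\]
has mass at least $1/(4m^2)$. In $E_1$, each $p$ meets at most $e^m$ values of $X'$. If $m$ is less than a large constant, we label $E_1$ by $X'$ and finish with \eqref{eq:gain}.

So let $m$ be large, and suppose that no appreciable $E''$ with constant $X'$ has $\Psi(E'')\ge\Psi(E')$. By \eqref{eq:gain}, there is $\theta_0$ with
\[
\log(1/\theta_0)=\alpha m/\tau'+O(\log m)
\]
for which the following holds.
\begin{enumerate}
\item[$(*)$] If part of $E_1$ is labelled so that the label determines $X'$, with $M_A\le e^m$ and $M_B\le m^2$, then the classes of mass at most $\theta_0$ have total mass less than $m^{-3}$.
\end{enumerate}
We will delete edges of total mass $O(m^{-3})$ from $E_1$, and get a contradiction from those that remain. Put
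\[
Y_p=y_p-\frac1{x_p-b}+\frac1{a-b},\qquad Y_q=y_q+\frac1{a-x_q}.
\]
By \eqref{eq:edge} and \eqref{eq:comm}, each edge satisfies
\begin{equation}\label{eq:line}
Y_p-Y_q=-2(x_p-a)(x_q-b)\,\omega,\qquad |\omega-1|<1 .
\end{equation}
Let $r=|x_p-a|$ and $r'=|x_q-b|$. The disc $V=\bar D(Y_p,rr')$ contains the two disjoint discs $V_p=D(Y_p,rr')$ and $V_q=D(Y_q,rr')$. By \eqref{eq:line}, once $p$ is given, $X'$ and $V_q$ determine each other. Once $q$ is given, so do $X$ and $V_p$. Let $\pi$ be the distribution of $Y_q$ on $E'$.

First delete the edges with $\pi(V)\le\theta_0$. Label such an edge by $X'$ and the largest disc around $Y_q$ of $\pi$-mass at most $\theta_0$. This is also the largest such disc around $Y_p$, so $(*)$ applies. Note that any point $Y\in F$ lies in only $O(m)$ discs $D(Y,s)$ that are $\pi$-light and have $\pi(\bar D(Y,s))>\theta_0$.

Next delete the edges for which $V_q$ is not $\pi$-light. For these, $V_p$ is $\pi$-light. So each $p$ has $O(m)$ possibilities for $V$, and each $V$ determines $V_q$ and hence $X'$. These edges therefore have mass $O(me^{-m})$. In the same way, delete the edges for which $V_p$ is not $\pi$-light, of mass $O(me^{-\kappa m})$. Now every vertex meets only $O(m)$ values of $V$.

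Call $(r',X,V_p)$ the \emph{point} of an edge and $(r,X',V_q)$ its \emph{line}. Each $p$ meets $O(m)$ points and at most $e^m$ lines, and each $q$ meets $O(m)$ lines. By $(*)$ we may delete the lines of mass at most $\theta_0$, which leaves at most $1/\theta_0$ lines. Finally, repeatedly delete any point that shares edges with fewer than $e^m/m^4$ lines, and any line that shares edges with fewer than $e^{\kappa m}/m^4$ points. Deleting points costs each $p$ at most $O(m)\,e^m/m^4$ values of $X'$, so it costs mass $O(m^{-3})$. The same goes for lines.

Some edges remain. Both the point and the line of an edge determine $(r,r',V)$, so we may fix a value of this triple that occurs. Choose $z,z',Y_0$ with $|z|=r$, $|z'|=r'$ and $Y_0\in V$. In the plane over the residue field, with coordinates $(\xi,\upsilon)$, represent the point and the line of an edge by the reductions of
\[
\Bigl(\frac{x_p-a}{z},\ \frac{Y_p-Y_0}{zz'}\Bigr)\qquad\text{and}\qquad \upsilon=-2\,\frac{x_q-b}{z'}\,\xi+\frac{Y_q-Y_0}{zz'} .
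\]
This representation is injective, and by \eqref{eq:line} each edge gives an incidence. There are $n_2\le1/\theta_0$ lines, and the number $n_1$ of points is finite because each is on at least two lines. The number $I$ of incidences is at least $n_1e^m/m^4$ and at least $n_2e^{\kappa m}/m^4$. So the Szemer\'edi--Trotter theorem gives
\[
n_1^2n_2\,e^{(2+\kappa)m}m^{-12}\le I^3=O(n_1^2n_2^2).
\]
Hence $\log(1/\theta_0)\ge(2+\kappa)m-O(\log m)$, which contradicts \eqref{eq:kappa} for large $m$.
\end{proof}

\begin{lemma}\label{lem:light}
After possibly exchanging the two sides, there is a constant $C_1$ such that the following holds for infinitely many standard $J$. There is a set $E^J\subset E_0$ of mass at least $\PP(E_0)/5$ such that, for each $pq\in E^J$, the point $x_p$ lies in at least $J$ proper subdiscs of $D_0$ that are $\PP_q$-light and have $\PP$-mass at least $e^{-C_1J}$.
\end{lemma}

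\begin{proof}
A \emph{cell} is an appreciable set $E'\subset E_0$, together with discs $D\subset D_0$ and $D'\subset D_0'$ containing all of its $x_p$ and $x_q$ respectively. A \emph{successor} of it is a cell $(E'',D_1,D_1')$ with $E''\subset E'$, $D_1\subset D$ and $D_1'\subset D'$, such that for each $pq\in E''$ there is a $\PP_q$-light disc $\Delta$ with $D_1\subset\Delta\subsetneq D$, or a $\PP_p$-light disc $\Delta$ with $D_1'\subset\Delta\subsetneq D'$.

We first show that every cell has a successor with $\Psi(E'')\ge\Psi(E')-C$, for a constant $C$. Let $\nu$ be the distribution of $x_p$ on $E'$. Split $D$ into a $\nu$-centre $a$ and the discs $D(x,|x-a|)$, split each of these discs in the same way, and so on. A disc of generation $i$ has $\nu$-mass at most $2^{-i}$. For each $q$, choose a $\PP_q$-centre $c_q$ of $D$. For an edge $pq$, let $i\ge0$ be the last generation in which the piece containing $x_p$ also contains $c_q$. Define $j$ in the same way on the other side. By Lemma~\ref{lem:labels} with $M=1$, both $i$ and $j$ are finite almost everywhere. So some standard pair $(i,j)$ has relative mass at least $\frac13(i+1)^{-2}(j+1)^{-2}$.

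Label these edges by their two pieces, of generations $i$ and $j$. Then $M_A=M_B=1$, and each appreciable class has relative mass at most $2^{-\max(i,j)}$. By \eqref{eq:gain}, we can pass to one class and lose at most a constant in $\Psi$. Now apply Lemma~\ref{lem:step}, with $a$ and $b$ the centres of its two pieces. Suppose that $X$ is constant on the resulting set; the other case is symmetric. As $X$ has generation $i+1$, it does not contain $c_q$. So it lies in the $\PP_q$-light disc $D(x_p,|x_p-c_q|)$, and we have found a successor.

Next we partition a cell into successors. For $l=1,2,\dots$ in turn, add a maximal family of disjoint successors with $\Psi\ge\Psi(E')-C-2l$. After stage $l$ the remainder has relative measure at most $e^{-l}$. Otherwise it would contain an internal set with $\Psi\ge\Psi(E')-2l$, and we could add a successor of that set. So almost every edge is covered, and the average of $C+2l$ is bounded by a constant.

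Start from $(E_0,D_0,D_0')$ and partition $2J$ times. By Markov's inequality, at least half of $E_0$ ends up in cells with $\Psi\ge-O(J)$. By \eqref{eq:psi}, these cells have mass at least $e^{-C_1J}$. Each of their edges has collected at least $J$ light discs on one of the two sides, and each of these discs has at least the mass of the final cell.
\end{proof}

The last step is modelled on the high entropy method of Einsiedler and Katok \cite{EK}, in which randomness in two noncommuting directions forces invariance under their commutator.

\begin{lemma}\label{lem:terminal}
Almost every edge has terminal ends.
\end{lemma}

\begin{proof}
We derive a contradiction from Lemma~\ref{lem:light}. Fix a large standard integer $n$. A \emph{binary system} is a family of discs $\Delta_w\subset D_0'$, indexed by the binary words of length at most $n$, such that $\Delta_{w0}$ and $\Delta_{w1}$ are disjoint and $\Delta_w$ is the smallest disc containing both.

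\medskip\noindent\emph{Step 1: choosing a binary system.}
We claim that there is a constant $\gamma=\gamma(n)>0$ with the following property. For every $E^*\subset E_0$ of mass at least $\PP(E_0)/5$, there are a binary system and a set $A_1\subset A$ such that $\PP(p\in A_1)\ge\gamma$ and
\[
\PP_p(pq\in E^*,\ x_q\in\Delta_w)\ge\gamma\qquad\text{for all $p\in A_1$ and all $w$.}
\]
By overspill, it is enough to find some standard $\gamma>0$ for each $E^*$ separately. By (F1) and Lemma~\ref{lem:transfer}, for almost every $pq\in E^*$ a disc around $x_q$ is appreciable if and only if it is appreciable for $\nu_p=\PP_p(\,\cdot\mid E^*)$. Fix $p$ for which this holds $\nu_p$-almost everywhere, and consider a $\nu_p$-appreciable disc with $\nu_p$-centre $b$. By (F2) and branching, almost every point $x$ in it has $D(x,|x-b|)$ appreciable for $\nu_p$. These discs are light, so there are at least two of them. Repeating this $n$ times gives a binary system of $\nu_p$-appreciable discs. Choose a point $s_w\in\Sigma$ in each leaf, and enlarge the leaf to $D(s_w,|s_w-s_{w'}|)$, where $w'$ is the sibling of $w$. Only countably many systems arise in this way, so one of them works for a set of $p$ of positive measure. This proves the claim.

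Apply the claim to $E^J$, and let $\nu$ be the distribution of $p$ under $\PP$, conditioned on $p\in A_1$. From now on, $o(1)$ refers to standard $J\to\infty$ with $n$ fixed. Write $\Delta_w=b_w+\varpi^{j_w}O$ and $\psi_w(p)=y_p-1/(x_p-b_w)$. For $i\ge1$, partition $A_1$ according to
\[
x_p\bmod\varpi^i\qquad\text{and}\qquad\psi_w(p)\bmod\varpi^{i+j_w},
\]
and let $\mathcal C_{i,w}(p)$ be the class of $p$. By \eqref{eq:comm}, this partition does not depend on the choice of $b_w\in\Delta_w$. It gets finer when $i$ increases or $w$ is extended. Taking $b_w=x_q$, we see the following.
\begin{enumerate}
\item[$(**)$] If $x_q\in\Delta_w$, then neighbours of $q$ in $A_1$ with the same $x_p\bmod\varpi^i$ have the same class $\mathcal C_{i,w}(p)$.
\end{enumerate}
Call the level $i$ \emph{early} for $p$ if $x_p+\varpi^iO$ has $\PP$-mass at least $e^{-C_1J}$. The \emph{digit} of $p$ at level $i$ is $x_p\bmod\varpi^{i+1}$.

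\medskip\noindent\emph{Step 2: many classes are active.}
Put $C_2=4C_1/\tau$ and $\gamma_1=e^{-8C_2}$. Call a class $\mathcal C_{i,w}$ \emph{active} if two different digits have relative $\nu$-mass at least $\gamma_1$ in it, and it contains a class $\mathcal C_{i+1,w}$ of relative mass at least $\gamma_1$. We claim that for each $w$, with $\nu$-probability $1-o(1)$, the class $\mathcal C_{i,w}(p)$ is active for at least $J/8$ early levels $i$.

Consider first the $p$ such that $\nu(\mathcal C_{i,w}(p))<e^{-C_2J}$ for some early $i$. Label each edge $pq$ at such a $p$ with $x_q\in\Delta_w$ by the least such $i$ and the class $\mathcal C_{i,w}(p)$. By $(**)$, different labels at $q$ have disjoint discs $x_p+\varpi^iO$, so there are at most $e^{C_1J}$ of them. By Lemma~\ref{lem:labels}, the labelled edges have mass at most $2e^{-C_1J}$. So these $p$ have $\nu$-mass at most $2e^{-C_1J}/\gamma^2=o(1)$. For any other $p$, at most $J/8$ levels $i$ with $i+1$ early have $\nu(\mathcal C_{i+1,w}(p))<\gamma_1\nu(\mathcal C_{i,w}(p))$.

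In each class $\mathcal C_{i,w}$ choose a digit of largest mass and call it \emph{popular}. It remains to show that, with probability $1-o(1)$, the digit of $p$ is not the popular one for at least $J/4$ levels $i$ with $i+1$ early. Fix $q$ with $x_q\in\Delta_w$, and reveal one by one the digits of a random neighbour $p$ with $x_p\in D_0$. Before each digit, a gambler predicts the popular digit of the class given by $(**)$, or anything if no neighbour in $A_1$ has the digits seen so far. If the predicted disc is $\PP_q$-light, she bets half of her capital on it at even odds. Her capital is a nonnegative supermartingale. If $p\in A_1$ has fewer than $J/4$ unpopular digits at the levels in question and $pq\in E^J$, then over these levels she wins at least $3J/4$ times and loses at most $J/4$ times. This multiplies her capital by at least $(27/16)^{J/4}$. By the maximal inequality, such edges have mass at most $(16/27)^{J/4}$. Dividing by $\gamma^2$ proves the claim.

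\medskip\noindent\emph{Step 3: an active class loses variance.}
Regard different digits as orthonormal vectors, so that a random digit has a variance. Let $\mathcal C_{i,w}$ be an active class with $|w|<n$, and fix a point $p_0$ in it. For a $\nu$-random $p$ in this class, let $\xi$ and $\upsilon_0,\upsilon_1$ be the residues of
\[
\frac{x_p-x_{p_0}}{\varpi^i}\qquad\text{and}\qquad\frac{\psi_{wt}(p)-\psi_{wt}(p_0)}{\varpi^{i+j_w}}\quad(t=0,1).
\]
Then $\xi$ encodes the digit, and $\upsilon_t$ is constant on each class $\mathcal C_{i,wt}$. By \eqref{eq:comm}, $\upsilon_1=\upsilon_0+c\,\xi$ for a fixed $c\ne0$. Put $\delta=\gamma_1^3/24$. We claim that conditioning on one of $\upsilon_0,\upsilon_1$ lowers the expected variance of the digit by at least $\delta^2$.

Suppose not, and write $f_t(y)=\Pr(\upsilon_t=y)$. Then
\[
|\Pr(\xi=x,\ \upsilon_t=y)-\Pr(\xi=x)f_t(y)|<\delta\qquad\text{for all $x,y,t$.}
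\]
There are two values $x=x_1,x_2$ with $\Pr(\xi=x)\ge\gamma_1$, and for both we get $|f_0(y)-f_1(y+cx)|<2\delta/\gamma_1$. So $f_0$ changes by less than $\gamma_1^2/6$ under translation by $c(x_1-x_2)$. As the class is active, $f_0(y)\ge\gamma_1$ for some $y$. Then $f_0>\gamma_1/2$ at each of the points $y+lc(x_1-x_2)$ with $0\le l\le3/\gamma_1$. These points are distinct because the residue field has characteristic zero, so their total probability exceeds $1$. This proves the claim.

\medskip\noindent\emph{Step 4: the contradiction.}
Let $\mathcal E_w\ge0$ be the $\nu$-expectation of the sum, over the early levels $i$ of $p$, of the variance of the digit in $\mathcal C_{i,w}(p)$. Whether $i$ is early depends only on $x_p\bmod\varpi^i$, and refining a partition does not increase the expected variance. So for large $J$, Steps 2 and 3 give
\[
\mathcal E_w-\tfrac12(\mathcal E_{w0}+\mathcal E_{w1})\ge\delta^2J/32\qquad(|w|<n).
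\]
Hence the empty word has $\mathcal E_\emptyset\ge n\delta^2J/32$. For an upper bound, we condition only on $x_p\bmod\varpi^i$. If $i(p)$ is the last early level, then
\[
\mathcal E_\emptyset\le\EE\sum_{i\le i(p)}\Bigl(1-\frac{\nu(x_p+\varpi^{i+1}O)}{\nu(x_p+\varpi^{i}O)}\Bigr)\le1+\EE\log\frac1{\nu(x_p+\varpi^{i(p)}O)}\le C_1J+2 .
\]
The last inequality holds because, by (F1), the logarithm exceeds $C_1J+s$ with probability at most $e^{-s}$. Since $\delta$ and $C_1$ do not depend on $n$, this is a contradiction when $n$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prime}]
Suppose that a function on the vertices takes the same value at both ends of almost every edge. By Lemma~\ref{lem:labels}, countably many values $z$ cover almost all edges. Let $s_z,t_z$ be the standard parts of the densities of their level sets in $A$ and $B$. By \eqref{eq:holder},
\[
1\le\sum_zs_z^\alpha t_z^\beta\le\sum_z\Bigl(\frac{\alpha s_z+\beta t_z}{1+\tau}\Bigr)^{1+\tau}.
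\]
The numbers in brackets have sum at most $1$, so $s_z=t_z=1$ for some $z$.

By Lemmas~\ref{lem:sharp} and~\ref{lem:terminal}, this applies to the function that sends a vertex to the most common value of $|\zeta|$ on its edges. So after a normalization, $|\zeta_{pq}|=1$ for almost every edge. By \eqref{eq:edge}, it then also applies to the function $(x\bmod O,\ y\bmod O)$. A translation finishes the proof.
\end{proof}

\section{Unit Distances and Heights}\label{sec:heights}

For a number field $F$, let $|\cdot|_v$ extend the usual absolute values of $\mathbb Q$, and put $n_v=[F_v:\mathbb Q_v]/[F:\mathbb Q]$. The \emph{height} of $z\in F$ is $h(z)=\sum_vn_v\log\max(1,|z|_v)$. It does not depend on $F$, and $h(1/z)=h(z)$. By a theorem of Loher and Masser \cite{LM}, a field of degree $D\ge2$ has $O(e^{2DH}D\log D)$ elements of height at most $H$, with an absolute constant.

Given a place $v$ and a normalization, put $R_p=\max(1,|x_p|_v,|y_p|_v)$. The first lemma says that the monodromy does not notice a vertex with large $R_p$ unless one of its neighbours on the walk is large too.

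\begin{lemma}\label{lem:trace}
If $W$ is a closed walk of length $j$, then every coefficient of $\tr M_W$ has absolute value at most
\[
C_v^{\,j}\prod_{pq\in W}\min(R_p,R_q)^3
\]
at $v$, where $C_v=1$ for finite $v$ and $C_v$ is an absolute constant for infinite $v$.
\end{lemma}

\begin{proof}
A normalization conjugates all the $M(\zeta)$ by the same diagonal matrix, so it does not change the trace. Put
\[
U_p=\begin{pmatrix}1&\lambda x_p\\0&1\end{pmatrix}\ \text{ if }|x_p|\ge|y_p|,\qquad U_p=\begin{pmatrix}1&0\\\lambda y_p&1\end{pmatrix}\ \text{ otherwise.}
\]
Replacing each $M(\zeta_{pq})$ by $U_p^{-1}M(\zeta_{pq})U_q$ does not change the trace either. Write $\ll$ for an inequality whose constant is $1$ if $v$ is finite, and absolute otherwise. Suppose that $|x_p|\ge|y_p|$, the other case being symmetric, and let $\zeta=\zeta_{pq}$. Then
\[
U_p^{-1}M(\zeta)=\begin{pmatrix}1-\lambda^2(1+x_q/\zeta)&-\lambda x_q\\ \lambda/\zeta&1\end{pmatrix}.
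\]
Either $|\zeta|\ge1$, or else $|y_p|\le|x_p|\ll R_q$. In both cases $|1/\zeta|\ll R_q$, by \eqref{eq:edge}. So the coefficients of $U_p^{-1}M(\zeta_{pq})U_q$ are $\ll R_q^3$. The adjugate of this matrix is $U_q^{-1}M(\zeta_{qp})U_p$, so they are also $\ll R_p^3$.
\end{proof}

For a graph $G$ with $n$ vertices and $e$ edges, put $\dens G=e/n^{1+\tau}$. The second lemma makes any one place harmless at the cost of a constant factor. Its first step is familiar from semi-separated pair decompositions \cite{AH}.

\begin{lemma}\label{lem:small}
There is $c=c(\tau)>0$ with the following property. For every unit distance graph $G$ with coordinates in $F$ and every place $v$, there are a subgraph $G'$ with $\dens G'\ge c\dens G$ and a normalization such that every edge of $G'$ has an end with $R_p\le4$.
\end{lemma}

\begin{proof}
Pass to a subgraph that maximizes $\dens$, with $n$ vertices and $e$ edges. Then any $sn$ vertices span at most $s^{1+\tau}e$ edges, and all degrees are at least $e/n$. Choose $\delta$ with $(16\delta)^\tau=1/64$. Let $D=\bar D(x_0,r)$ be a disc of least radius $r\ge0$ that contains $x_p$ for at least $\delta n$ vertices, say for $sn$ vertices. At least $se/2$ edges have an end in $D$.

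Those among them with $|\zeta|<r$ are spanned by disjoint sets of at most $16\delta n$ vertices each, and at most $16sn$ vertices in all. For finite $v$ these sets are the open discs of radius $r$ in $D$. For infinite $v$ we use the single set $\bar D(x_0,2r)$, which is covered by $16$ discs of radius less than $r$. So there are at most $16s(16\delta)^\tau e=se/4$ such edges. Thus at least $\delta e/4$ edges have an end in $D$ and $|\zeta|\ge r$.

Keep only these edges, and repeat the whole argument for the coordinate $y$. Now every edge also has an end with $y$ in a disc $D'=\bar D(y_0,r')$, and $|1/\zeta|\ge r'$. If for half of the edges a single end has both $x\in D$ and $y\in D'$, we keep those edges and normalize with $x_0$, $y_0$ and $z$ equal to one of their steps.

Otherwise we keep the other edges. Each has an end $p$ with $x_p\notin D$, $y_p\in D'$ and an end $q$ with $x_q\in D$, $y_q\notin D'$. Then $|\zeta|$ is within a factor $2$ of both $|x_p-x_0|$ and $1/|y_q-y_0|$. Sort the edges by the dyadic range of $|\zeta|$. Each vertex meets at most three ranges, so one range retains a third of the density. If we normalize by one of its steps, all of its vertices have $R_p\le4$.
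\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that for every $N$ there is a set $P$, with coordinates in a real number field $K$ of degree $d$, such that $u(P)>N^d|P|^{1+\tau}$. All objects below depend on $N$, and we let $N\to\infty$. Put $F=K(i)$ and $\ell=\sqrt{\log N}$. Call a place of $F$ \emph{small} if it is infinite or lies over a prime at most $\ell$, and \emph{large} otherwise. There are at most $2d\ell$ small places, and their weights $n_v$ add up to at most $\ell$.

Apply Lemma~\ref{lem:small} to each small place in turn, and remember the normalization for each. The resulting graph has $\dens\ge N^dc^{2d\ell}$. Make it bipartite by taking two copies of the vertex set, and pass to a subgraph $(A,B,E)$ that maximizes $|E|/\Phi_\eta(|A|,|B|)$, with $\eta=1/\ell$. We have $\Phi_\eta(n,n)\le2^\ell n^{1+\tau}$ and $\Phi_\eta(a,b)\ge\max(a,b)\min(a,b)^\tau$. So for large $N$,
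\begin{equation}\label{eq:many}
|E|\ge N^{d/2}\max(|A|,|B|),\qquad|E|\ge N^{d/2}(|A||B|)^{3/5}.
\end{equation}

By Theorem~\ref{thm:prime}, applied to the worst large place for each $N$, there is $\delta=o(1)$ such that every large place has a normalization in which the vertices with $R_p>1$ have density at most $\delta$ on each side. At all but finitely many places we keep the original coordinates and have $R_p=1$ for all $p$. Let $m_v(p)$ be the value of $\log R_p$ at $v$, and put
\[
m(p)=\sum_{v\text{ large}}n_vm_v(p),\qquad w(pq)=\sum_{v\text{ large}}n_v\min(m_v(p),m_v(q)).
\]
Let $S=S_{v,s,t}$ be the set of vertices with $m_v>t$ and $m\le s$. By \eqref{eq:expand},
\[
\PP(p,q\in S)\le\delta^\tau\bigl(\mu(S\cap A)+\mu(S\cap B)\bigr)\qquad(t>0).
\]
Integrating, with the convention $0/0=0$, we get
\[
\EE\,\frac{w(pq)}{\max(m(p),m(q))}=\sum_{v\text{ large}}n_v\int_0^\infty\!\!\int_0^\infty\PP(p,q\in S_{v,s,t})\,\frac{ds}{s^2}\,dt\le2\delta^\tau .
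\]
So at least three quarters of the edges satisfy
\begin{equation}\label{eq:w}
w(pq)\le8\delta^\tau\max(m(p),m(q)).
\end{equation}
Keep only these. Then repeatedly delete vertices of $A$ of degree less than $|E|/(4|A|)$, and vertices of $B$ of degree less than $|E|/(4|B|)$. A nonempty graph $G_N$ remains.

Let $H$ be the largest height of a ratio $\zeta_{pq}/\zeta_{pq'}$ for adjacent edges of $G_N$. All degrees are at least $N^{d/2}/4$, so the bound of Loher and Masser gives $H\ge c'\log N$ for an absolute $c'>0$. In particular $\ell=o(H)$.

Let $p$ be a vertex of $G_N$, on either side, for which $m(p)$ is largest, and let $q,q'$ be two of its neighbours. Let $v$ be a large place with $m_v(p)>\max(m_v(q),m_v(q'))$. We have
\[
\frac{\zeta_{pq}}{\zeta_{pq'}}-1=\frac{x_{q'}-x_q}{x_p-x_{q'}}=\frac{y_q-y_{q'}}{y_p-y_q},
\]
and one of the two fractions shows that this number has absolute value at most $\exp(\max(m_v(q),m_v(q'))-m_v(p))$ at $v$. Computing the height of its reciprocal gives
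\[
H+\log2\ge m(p)-w(pq)-w(pq')\ge(1-16\delta^\tau)\,m(p).
\]
By \eqref{eq:w}, all edges of $G_N$ therefore have $w=o(H)$, uniformly. By Lemma~\ref{lem:trace}, for a closed walk $W$ of fixed length $j$, the coefficients of $\tr M_W$ have height at most
\begin{equation}\label{eq:traces}
3\sum_{pq\in W}w(pq)+O(j\ell)=o(H).
\end{equation}

Now let $G$ be an ultraproduct of the graphs $G_N$, and let $L$ be the corresponding ultrapower of the field of algebraic numbers, with complex conjugation. Let $k\subset L$ consist of the sequences whose height is $o(H)$ along the ultrafilter. By the standard bounds for the heights of sums, products and roots of polynomials, $k$ is an algebraically closed field. It is preserved by conjugation. Condition (ii) of Theorem~\ref{thm:bicycle} holds by \eqref{eq:traces}.

To check (i), take a vertex $p$ of $G_N$, say in $A$, and a nonzero polynomial $f$ of bounded degree. Build a walk from $p$ one step at a time. At each step, all but at most $\deg f$ choices keep the partly evaluated polynomial nonzero. By \eqref{eq:many}, the number of walks of length five with $f\ne0$ is at least
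\[
\Bigl(\frac{|E|}{8|A|}\Bigr)^3\Bigl(\frac{|E|}{8|B|}\Bigr)^2\ge8^{-5}N^{5d/2}|B| .
\]
They all end in $B$, so unboundedly many of them have the same end. This gives (i).

Theorem~\ref{thm:bicycle} now says that every ratio $\zeta_{pq}/\zeta_{pq'}$ of $G$ lies in $k$. But one of these ratios has height $H$. This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:den}]
For $z\in\mathbb Q(i)$, let $\mathfrak d(z)\subset\mathbb Z[i]$ be its denominator ideal, and let $N_z$ be the norm of this ideal. Fix $p\in P$. It is enough to bound the number of its neighbours $q$ with $N_q\le N_p$. Define the \emph{type} of $q$ to be the pair
\[
\gcd(\mathfrak d(p),\mathfrak d(q)),\qquad\gcd(\mathfrak d(p),\mathfrak d(\zeta_{pq})).
\]
Since $N_p\le Q^2$, the divisor bound shows that there are $Q^{O(1/\log\log Q)}$ types. We claim that if $q\neq q'$ have the same type, then $|q-q'|^2N_qN_{q'}/N_p^2$ is an integer. This gives $|q-q'|\ge1$, so each type contains at most six neighbours, and the theorem follows.

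Write $\zeta=\zeta_{pq}$ and $\zeta'=\zeta_{pq'}$. Then
\begin{equation}\label{eq:chord}
|q-q'|^2=2-\frac{\zeta}{\zeta'}-\frac{\zeta'}{\zeta}=-\frac{(q-q')^2}{\zeta\zeta'} .
\end{equation}
Fix a Gaussian prime. Let $a,b\ge0$ be its exponents in $\mathfrak d(p)$ and $\mathfrak d(\bar p)$, let $-j,-j'$ be the orders of $\zeta,\zeta'$, and let $e,e'$ be the orders of $N_q/N_p$ and $N_{q'}/N_p$. We must show that $|q-q'|^2$ has order at least $-e-e'$.

Suppose first that the exponent of the prime in $\mathfrak d(q)$ is some $a_0<a$. The same then holds for $q'$, and this forces $j=j'=a$ and $e=e'=a_0-a$. The last expression in \eqref{eq:chord} has order at least $2a-2a_0$, as required. The case where the exponent in $\mathfrak d(\bar q)$ is less than $b$ is symmetric.

In the remaining case, the equations $q=p-\zeta$ and $\bar q=\bar p-1/\zeta$ show that $e$ is the distance from $j$ to the interval $[-b,a]$, and similarly for $e'$ and $j'$. The type determines the point of this interval that is nearest to $j$. So $|j-j'|\le e+e'$, and the middle expression in \eqref{eq:chord} gives the required bound.
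\end{proof}

\section{Lower Bounds}\label{sec:lower}

Erd\H os's construction \cite{Erd} shows that Theorem~\ref{thm:den} is tight up to the value of $C$. Let $Q$ be the product of the first $j$ primes congruent to $1$ modulo $4$, and take the $n=9Q^2$ points $(a/Q,b/Q)$ with $0\le a,b<3Q$. The number $Q^2$ is a sum of two squares in $4\cdot3^j$ ways, so each of the $Q^2$ central points has $4\cdot3^j$ neighbours. Since $j$ is of order $\log Q/\log\log Q$, there are at least $n\,Q^{c/\log\log Q}$ unit distances.

We know no better construction with rational coordinates, so there is still a gap between $n^{1+c/\log\log n}$ and Theorem~\ref{thm:main}. The examples of \cite{OAI1,ABG} have degree $d$ of order $\log n$ and $e^{cd}n$ unit distances. They are consistent with a bound of the form $C_\varepsilon^d\,n^{1+\varepsilon}$, and they show that in such a bound the exponential dependence on $d$ would be necessary. To lower the exponent $6/5$, one would have to improve our proof in two places, since both the choice of $\kappa$ in \eqref{eq:kappa} and the count of paths of length five use $\tau>1/5$.

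Finally, Theorem~\ref{thm:main} depends on the arithmetic of the circle, and not only on its convexity. The integer grid $\{1,\dots,m\}\times\{1,\dots,m^2\}$ has $n=m^3$ points and at least $cn^{4/3}$ pairs whose difference has the form $(t,t^2)$. So the theorem fails if the unit circle is replaced by a parabola. This is the example behind Valtr's strictly convex norm with $cn^{4/3}$ unit distances \cite{Val}.

\end{document}
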